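\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\sE}{\mathsf E}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Blow-up rate of radial solutions to the 3D energy critical wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study radial solutions of the focusing quintic wave equation in three dimensions that blow up at a finite time $T$, without assuming any bound on their energy norm. We prove that $|u|\le C(|x|^{-1/2}+(T-t)^{-1/2})$ for $t$ near $T$, and that the time-averaged energy norm on every ball of radius $T-t$ is at most $C$, where $C$ is an absolute constant. Thus type I blow-up obeys the self-similar rate. We then show that the solution is regular at the origin, or concentrates exactly one ground state there, or has the ODE blow-up profile, unless its rescaled values on the backward light cone oscillate forever and repeatedly exceed those of the ODE solution by a fixed amount. Whether this last case occurs is left open.
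\end{abstract}

\section{Introduction}

\subsection{Background}

This work concerns real radial solutions of
\[
 \partial_t^2u-\Delta u=u^5\quad\hbox{in }\R^3\times[0,T),\qquad \vec u(0)=(u,u_t)|_{t=0}\in\dot H^1\times L^2. \qquad\hbox{(CP1)}
\]
We write $\cH$ for the radial part of $\dot H^1\times L^2$. Solutions are continuous in $\cH$ and belong to $L^5L^{10}$ on compact time intervals. The energy $E(u)=\int(\frac12|\nabla_{t,x}u|^2-\frac16u^6)\dd x$ is conserved, and both the equation and the energy are unchanged by the dilations $u\mapsto\sigma^{1/2}u(\sigma x,\sigma t)$. Two explicit families govern the known singularities. They are the ground states $\pm W_\lambda$ and the ODE solutions $\pm\kappa(T-t)^{-1/2}$, where
\[
 W_\lambda(x)=\left(\frac\lambda3+\frac{|x|^2}{\lambda}\right)^{-1/2},\qquad W=W_1,\qquad \kappa=\left(\frac34\right)^{1/4}.
\]

\paragraph{Type II blow-up} Duyckaerts-Kenig-Merle divided radial blow-up into two classes.

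\begin{theorem}[\cite{DKM}]\label{thm:DKM}
If a radial solution blows up at $T<\infty$, then either $\|\vec u(t)\|_{\cH}\to\infty$ as $t\to T$ (type I), or there are $\vec v\in\cH$, $J\ge1$, signs $\zeta_j$ and scales $\lambda_J(t)\ll\dots\ll\lambda_1(t)\ll T-t$ such that (type II)
\[
 \vec u(t)=\vec v+\sum_{j=1}^J\zeta_j(W_{\lambda_j(t)},0)+o_{\cH}(1).
\]
\end{theorem}

Krieger-Schlag-Tataru \cite{KST} constructed type II solutions with $J=1$. Shen \cite{Shen} recently proved that $J\ge2$ is impossible.

\paragraph{Type I blow-up} These results say only that the norm of a type I solution diverges. Yet the numerical work of Bizo\'n-Chmaj-Tabor \cite{BCT} indicates that type I blow-up, with the ODE profile, is the typical one. Donninger \cite{Don} proved that this profile is stable under small radial perturbations in the energy space. For large data, the theorems above do not prevent a type I solution from collecting an unbounded amount of energy, or an unbounded number of bubbles, in its backward light cone.

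\paragraph{Blow-up rate} For the nonlinearity $|u|^{p-1}u$, Merle-Zaag \cite{MZ1,MZ2} proved that local energy norms obey the self-similar rate when $p$ is at most the conformal exponent, which is $3$ in three dimensions. Their proof uses the Lyapunov functional of Antonini-Merle \cite{AM}, which is not available for larger $p$. For $3<p<5$, weaker upper bounds are due to Killip-Stovall-Visan \cite{KSV} and Hamza-Zaag \cite{HZ1,HZ2}, and Kaabi \cite{Kaabi} obtained the self-similar rate under an approximation hypothesis. We know of no earlier self-similar bound for general radial solutions at the energy-critical exponent.

\subsection{Main topic and results}

Our aim is to describe radial blow-up without the type II assumption. The first result gives the rate.

\begin{theorem}\label{thm:rate}
There is an absolute constant $C_*$ with the following property. Let $u$ be a radial solution of (CP1) on $[0,T)$, $T<\infty$. Then for all $t$ sufficiently close to $T$ and all $x\in\R^3$,
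\begin{gather}
 |u(x,t)|\le C_*\left(|x|^{-1/2}+(T-t)^{-1/2}\right),\label{pointwise}\\
 \frac1{T-t}\int_t^{(t+T)/2}\!\!\int_{|x'-x|<T-t}\left(|\nabla_{t,x}u|^2+u^6\right)(x',t')\dd x'\dd t'\le C_*.\label{localnorm}
\end{gather}
\end{theorem}

Type II solutions show that the first term in \eqref{pointwise} is needed. The ODE solution saturates the second term, and also \eqref{localnorm}.

The second result concerns the singularity at the origin. It is stated in terms of the rescaled values of $u$ on the backward light cone,
\[
 U(s)=r^{1/2}u(r,T-r),\qquad r=e^{-s}.
\]
By \eqref{pointwise}, $|U(s)|\le2C_*$ for large $s$.

\begin{theorem}\label{thm:class}
Let $u$ be a radial solution of (CP1) on $[0,T)$, $T<\infty$. Exactly one of the following holds.
\begin{itemize}
\item[(a)] {\bf Regular point:} near $(0,T)$, $u$ coincides with a solution that is defined beyond $T$.
\item[(b)] {\bf One bubble:} near $(0,T)$, $u$ coincides with a type II solution that blows up at $T$ with $J=1$.
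\item[(c)] {\bf ODE blow-up:} for some sign $\zeta$,
\begin{equation}\label{ODE}
 \int^T\left\|(T-t)^{1/2}u(t)-\zeta\kappa\right\|^2_{L^\infty(|x|<T-t)}\frac{\dd t}{T-t}<\infty.
\end{equation}
\item[(d)] {\bf Oscillation at the self-similar rate:} there are $\delta,L>0$ such that, for all large $s$,
\[
 \operatorname*{osc}_{[s,s+L]}U\ge\delta,\qquad \max_{[s,s+L]}|U|\ge\kappa+\delta.
\]
\end{itemize}
In cases (a) and (b), $U(s)\to0$. In case (c), $U(s)\to\zeta\kappa$. In cases (c) and (d) there is $c>0$ such that, for each $r_0>0$ and all $t$ close to $T$,
\begin{equation}\label{loglower}
 \int_{|x|<r_0}\left(|\nabla_{t,x}u|^2+u^6\right)(x,t)\dd x\ge c\,|\log(T-t)|.
\end{equation}
\end{theorem}

\begin{remark}
We expect that (d) never occurs, but we do not prove this. It is excluded if $U$ converges, or if $\limsup|U|\le\kappa$. The theorem does rule out a solution that alternates between self-similar behaviour and longer and longer periods (in $s$) of type II behaviour.
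\end{remark}

\begin{remark}
Two intermediate results may be useful elsewhere. Proposition \ref{prop:axis} is a local, quantitative form of Shen's theorem that needs no bound on the energy. Lemma \ref{lem:Wplus} shows that the threshold solution $W^+$ of Duyckaerts-Merle \cite{DM} has the ODE blow-up profile.
\end{remark}

\subsection{General idea}

\paragraph{A spacelike shell} We measure the energy inside cones $|x|<\rho(T-t)$ with $\rho>2$. By the virial identity, the flux through such cones is coercive up to a constant on each dyadic scale. This use of the virial identity goes back to Levine \cite{Lev} and to \cite{AM,MZ1}. Since the energy is scale invariant, these constants add up, and we only learn that the local energy is $O(|\log(T-t)|)$. However, there are many good scales at which the solution is bounded in the shell $3<|x|/(T-t)<4$. At a good scale a large energy could still be located near the light cone or near the axis. We exclude both possibilities.

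\paragraph{The light cone} A weighted multiplier carries the bounds from the shell towards the light cone, with a loss. An integral equation controls a thin strip around the cone in terms of the values on the cone. Together they give a nonlinear recursive inequality, which can be closed at good scales.

\paragraph{The axis} We show that the Cauchy data on a timelike cylinder control the energy inside it. At a suitable time, the solution in the cylinder is a bounded perturbation of a single stationary solution. Two ideas here are borrowed. The first is that a solution without radiation must be stationary \cite{DKM}. The second is that the maximal function of the radiation obstructs a second bubble \cite{Shen}. The new difficulty is that, without an energy bound, blow-up limits may have infinite energy.

\subsection{Structure of this work}

Section 2 contains the basic identities and the results we quote. Sections 3 and 4 treat the axis and the light cone. Section 5 studies solutions that leave a neighbourhood of the ground states, and is needed only for Theorem \ref{thm:class}. Both theorems are proved in Section 6.

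\section{Preliminary results}

\paragraph{Notations} The constants in $\lesssim$, $c$ and $C$ are absolute unless a dependence is indicated. Let $\cW=\{(\pm W_\lambda,0):\lambda>0\}$. We set $w=ru$ and extend it as an odd function of $r$. Then
\[
 w_{tt}-w_{rr}=N\doteq\frac{w^5}{r^4},\qquad \|\vec u\|_{\cH}^2=4\pi\int_0^\infty(w_t^2+w_r^2)\dd r,\qquad |w|\lesssim |r|^{1/2}\|\vec u\|_{\cH}.
\]
We use the densities
\[
 H=w_t^2+w_r^2+\frac{w^6}{r^4},\qquad e=\frac{w_t^2+w_r^2}2-\frac{w^6}{6r^4},\qquad p=\frac{w^6}{12r^4},
\]
and the local energy $\sE(r,t)=\int_0^re\dd r'$. The null coordinates are $\xi=r-t$ and $\eta=r+t$. We write $w[\xi,\eta]$ when $w$ is viewed as a function of them. The equation becomes $w_{\xi\eta}=-N/4$.

\subsection{Basic identities}

Direct calculation gives
\begin{gather}
 {\rm d}\sE=e\dd r+w_tw_r\dd t=(w_\xi^2-p)\dd\xi+(w_\eta^2-p)\dd\eta,\label{energy}\\
 \partial_\eta(w_\xi^2)+\partial_\xi p=-\frac{2p}r,\qquad \partial_\xi(w_\eta^2)+\partial_\eta p=-\frac{2p}r,\label{null}\\
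 \tfrac12(\partial_t^2-\partial_r^2)w^2=w_t^2-w_r^2+\frac{w^6}{r^4},\quad\hbox{that is,}\quad \tfrac12\partial_\xi\partial_\eta w^2=w_\xi w_\eta-3p.\label{virial}
\end{gather}
On compact time intervals we use the integrated forms of such identities for finite-energy solutions. They follow by approximation with smooth solutions. The traces of $w_\xi,w_\eta$ that occur lie on segments in $\{r>0\}$, and they converge in $L^2$ by integrating $w_{\xi\eta}=-N/4$ along characteristics.

From \eqref{null} we get the sideways energy inequality
\begin{equation}\label{sideways}
 \partial_\eta\left(r^4(w_\xi^2+p)\right)+\partial_\xi\left(r^4(w_\eta^2+p)\right)=2r^3(w_\xi^2+w_\eta^2)\ge0.
\end{equation}
Integrate it over trapezoids with null sides that widen as $r$ increases, and average over their width. For $0<\delta\le r$ this gives
\begin{equation}\label{trace}
 \int_{|t'-t|<\delta/2}H(r,t')\dd t'\lesssim\frac1\delta\int_r^{r+\delta}\!\!\int_{|t'-t|<\delta}H\dd t'\dd r'.
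\end{equation}
We also use, for a function $f$ on an interval $I$,
\begin{equation}\label{GN}
 \sup_If^4\le4\|f\|_{L^6(I)}^3\|f'\|_{L^2(I)}+|I|^{-2/3}\|f\|_{L^6(I)}^4.
\end{equation}

\subsection{Two known results}

Besides Theorem \ref{thm:DKM} and the standard local, small data and perturbation theories (see \cite{KM}), we quote the following.

\begin{theorem}[Donninger {\cite[Theorem 1.1]{Don}}]\label{thm:Don}
There is $\delta_1>0$ with the following property. If radial data at $t=0$ are within $\delta_1$ of $(\kappa,\kappa/2)$ in $H^1\times L^2(|x|<2)$, then for some $T'>0$ the solution exists in the cone $\{|x|<T'-t\}$, is continuous in the $H^1\times L^2$ norm of the sections, and satisfies \eqref{ODE} with $T=T'$ and $\zeta=1$.
\end{theorem}

\begin{corollary}\label{cor:Don}
Let $u$ be a radial solution on $[t_1,T)$, $T<\infty$. If $\vec u(t_1)$ satisfies the hypothesis of Theorem \ref{thm:Don} up to a sign and a dilation, then (a) or (c) holds.
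\end{corollary}
\begin{proof}
Let $(0,T')$ be the vertex of the resulting cone. By \eqref{ODE}, $\|u(t)\|_{L^6(|x|<T'-t)}$ does not tend to zero as $t\to T'$, so $T'\ge T$. If $T'=T$, we have (c). If $T'>T$, then $\int_0^{3(T-t)}(w_t^2+w_r^2)\dd r\to0$ as $t\to T$. Fix $t$ close to $T$, and extend $w$ by a constant and $w_t$ by zero for $r>3(T-t)$. These data are small, so finite speed of propagation gives (a).
\end{proof}

\begin{theorem}[Duyckaerts-Merle {\cite[Theorem 1 and Section 6]{DM}}]\label{thm:DM}
There are radial solutions $W^\pm$ that converge exponentially to $(W,0)$ in $\cH$ as $t\to-\infty$. The solution $W^-$ satisfies $\|\nabla W^-\|_2<\|\nabla W\|_2$ and scatters forward in time. The solution $W^+$ satisfies $\|\nabla W^+\|_2>\|\nabla W\|_2$ and blows up in finite time. Every solution that converges exponentially to $(W,0)$ as $t\to-\infty$ is $W$ or a time translate of $W^\pm$.
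\end{theorem}

We have reversed the direction of time used in \cite{DM}.

\subsection{Averaged local energy}

Let $u$ be defined for $-2\le t<0$. For $R\in\{3,5\}$ set
\begin{gather*}
 \alpha(t)=[(t+2)(-1-t)]_+^4,\qquad \beta(\rho)=[(\rho-2)(R-\rho)]_+^4,\\
 \psi(y,t)=\alpha(t)\beta(|y/t|),\qquad \Psi(y,t)=\int_{|y|}^\infty\psi(y',t)\dd y'.
\end{gather*}
Given a centre $r_0\ge0$ and a scale $0<\sigma\le1$, we write
\[
 \langle\varphi,F\rangle=\frac1\sigma\iint_{\R^2}\varphi\Big(\frac{r-r_0}\sigma,\frac t\sigma\Big)F\dd r\dd t,
\]
and define $\cE=\langle\Psi,e\rangle$, $\cN=\langle\Psi,H\rangle$ and $\cD=\langle\psi,H\rangle$.

\begin{lemma}\label{lem:lyap}
We have
\[
 c\,\cN-C(1+r_0/\sigma)^2\le\cE\le\cN,\qquad \sigma\partial_\sigma\cE\ge c\,\cD-C(1+r_0/\sigma)^2.
\]
\end{lemma}
\begin{proof}
By \eqref{virial} and $\frac12|w_tw_r|\le\frac12w_t^2+\frac18w_r^2$,
\[
 e-\tfrac12|w_tw_r|+\tfrac18(\partial_t^2-\partial_r^2)w^2\ge\tfrac1{12}H.
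\]
Both $\varphi=\Psi$ and $\varphi=|y|\psi$ are nonnegative $C^2$ functions with compact support and $|\nabla^2\varphi|\lesssim\varphi^{1/3}$. We integrate by parts twice and use Young's inequality in the form $\sigma^{-3}\varphi^{1/3}w^2\le\varepsilon\sigma^{-1}\varphi w^6r^{-4}+C_\varepsilon\sigma^{-4}r^2$. The result is
\[
 \langle\varphi,e-\tfrac12|w_tw_r|\rangle\ge\tfrac1{24}\langle\varphi,H\rangle-C(1+r_0/\sigma)^2.
\]
The choice $\varphi=\Psi$ gives the lower bound for $\cE$. The upper bound is clear. Next,
\[
 \cE=\iint_{y>0}\psi(y,t)\big(\sE(r_0+\sigma y,\sigma t)-\sE(r_0-\sigma y,\sigma t)\big)\dd y\dd t.
\]
We differentiate using \eqref{energy}. Since $|t|\le|y|/2$ on the support of $\psi$, we obtain $\sigma\partial_\sigma\cE\ge\langle|y|\psi,e-\frac12|w_tw_r|\rangle$. The choice $\varphi=|y|\psi$ finishes the proof.
\end{proof}

\section{Estimates near the axis}

The next proposition makes no assumption on the size of $u$ in $\{r<1\}$.

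\begin{proposition}\label{prop:axis}
Let $K\ge1$ and $|b|\le1$. Let $u$ be a radial solution defined for $|t|\le5$, and suppose that
\[
 \int_{-5}^5H(1,t)\dd t\le K.
\]
Put $\gamma^2=\int_{-5}^5\left(w_t^2+(w_r-b)^2\right)(1,t)\dd t$. Then there are $t_0\in[-1,1]$ and $Q\in\{0\}\cup\{\pm W_\lambda:\lambda>0\}$ such that, with $q=rQ$,
\[
 \frac1r\int_0^r\left(w_t^2+(w_r-q')^2\right)(r',t_0)\dd r'\lesssim_K\gamma^2,\qquad 0<r\le1.
\]
In particular, $\|u(t_0)-Q\|_{L^\infty(r<1)}\lesssim_K\gamma$ and $\sE(1,t_0)\le C(K)$.
\end{proposition}
\begin{proof}
All constants in this proof may depend on $K$. Note that $\gamma\lesssim1$.

\paragraph{Step 1: choice of the time} We use the dilation multiplier $2rw_r-w$, as in \cite{KM}. It gives
\[
 \partial_r\mathcal P-\partial_t\mathcal J=2w_t^2,\qquad \mathcal J=w_t(2rw_r-w),
\]
where
\[
 \mathcal P=rw_t^2+\frac{(2rw_r-w)^2}{4r}+1-\frac{w^2}{4r}+\frac{w^6}{3r^3}.
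\]
We have $|\mathcal J|\le\mathcal P\simeq1+rH$, and $\mathcal P=1$ on the axis for smooth solutions. Let $k(t)=\int_0^1w_t^2\dd r$. Integration over $\{0<r<1,\ |t|<4+r\}$ gives $\int_{-4}^4k\lesssim1$. For $|t_0|\le1$ and $r\le1$, integration over $\{0<r'<r,\ |t-t_0|<2r-r'\}$ gives
\begin{equation}\label{poh}
 \int_{|t-t_0|<r}\mathcal P(r,t)\dd t\le4r+2\int_{|t-t_0|<2r}k(t)\dd t.
\end{equation}
Set
\[
 G_\pm(\tau)=(w_r\pm w_t)(1,\tau\mp1)-b,\qquad m(r)^2=\frac1{2r}\int_{|t-t_0|<r}w_t(r,t)^2\dd t.
\]
The integral of $\int_0^1m^2\dd r$ over $t_0\in[-1,1]$ is at most $\int_{-2}^2k$. By this and the weak type bound for the maximal function, we can choose $t_0\in[-1,1]$ such that $u(t_0)\in L^{10}$ and, for all $0<\delta\le2$,
\begin{equation}\label{goodtime}
 \int_0^1m^2\dd r\lesssim1,\qquad \int_{|t-t_0|<\delta}k\lesssim\delta,\qquad \int_{|\tau-t_0|<\delta}G_\pm^2\lesssim\gamma^2\delta.
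\end{equation}
Translate time so that $t_0=0$. By \eqref{poh} and \eqref{GN},
\begin{equation}\label{shellbound}
 \int_{-r}^rH(r,t)\dd t\lesssim1,\qquad \Phi(r)\doteq r^{-1/2}\sup_{|t|\le r}|w(r,t)|\lesssim1,\qquad 0<r\le1.
\end{equation}
For $|t|\le r\le1$, integration along characteristics gives
\begin{equation}\label{char}
 (w_r\pm w_t)(r,t)=b+G_\pm(t\pm r)+\int_r^1N\big(r',t\mp(r'-r)\big)\dd r'.
\end{equation}
On $[-r,r]$ the oscillation of $w(r,\cdot)$ is at most $2rm(r)$, so that of $N(r,\cdot)$ is at most $10\Phi^4m/r$. Subtracting the two identities \eqref{char}, we obtain
\begin{equation}\label{volterra}
 m(r)\lesssim\Gamma(r)\doteq\gamma+\int_r^1\Phi(r')^4m(r')\frac{\dd r'}{r'}.
\end{equation}
Formula \eqref{char} also shows that $m$ is continuous on $(0,1]$.

\paragraph{Step 2: a subcritical bound on $w_t$} We claim that
\begin{equation}\label{quarter}
 m(r)\lesssim r^{-1/4}.
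\end{equation}
Let $\mu(r)=1+\max_{r\le r'\le1}r'^{1/4}m(r')$. By \eqref{shellbound}, \eqref{volterra} and Gronwall's inequality, there is $C_1>1$ with $\mu(1)\le C_1$ and $\mu(r/2)\le C_1\mu(r)$. Suppose that $\sup\mu>C_1^{4L^2}$ for an integer $L$. For $1\le i\le2L^2$, let $R_i$ be the largest radius at which $\mu=C_1^{2i}$. Then $R_{i+1}<R_i/2$, and the maximum defining $\mu(R_i)$ is attained at $R_i$. The intervals $[R_i,2^LR_i]$ with $i>L^2$ lie in $(0,1]$ and cover no point more than $L+1$ times. By \eqref{goodtime}, the integral of $m^2$ over one of them is $O(1/L)$.

Consequently, if \eqref{quarter} fails, there are solutions $w_n$ and radii $r_n\to0$ such that $m_n(r_n)\to\infty$,
\[
 m_n(r_nr)\le r^{-1/4}m_n(r_n)\ \ (1\le r\le r_n^{-1}),\qquad \int_{r_n}^{Rr_n}m_n^2\dd r\to0\ \ \hbox{for all }R>1.
\]
On $\Omega=\{r\ge1,\ |t|\le r\}$ consider
\[
 \tilde w_n(r,t)=r_n^{-1/2}w_n(r_nr,r_nt),\qquad f_n(r,t)=\frac{(\partial_tw_n)(r_nr,r_nt)}{m_n(r_n)}.
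\]
By \eqref{shellbound}, the $\tilde w_n$ are locally bounded and equicontinuous. Also $\partial_t\tilde w_n\to0$ in $L^2_{loc}$. So a subsequence converges locally uniformly to a function $\bar w(r)$ with
\[
 \bar w''+\bar w^5/r^4=0,\qquad |\bar w|+r|\bar w'|\lesssim r^{1/2}.
\]
Let $V_n=5\tilde w_n^4/r^4$ and $V=5\bar w^4/r^4$. Both are $O(r^{-2})$. By \eqref{char} and \eqref{goodtime},
\[
 f_n(r,t)=o(1)-\frac12\int_r^{1/r_n}\!\!\int_{|t'-t|<r'-r}V_nf_n\dd t'\dd r',
\]
where $o(1)$ tends to zero in $L^2(-r,r)$, locally uniformly in $r$. Pass to a weak limit $f$ of $f_n$ in $L^2_{loc}$. Since $\int_{-r}^r|f_n|\dd t\le2r^{3/4}$, the double integral is $O(r^{-1/4})$ and converges pointwise. Hence $f$ is continuous, $|f|\lesssim r^{-1/4}$, $\|f(1,\cdot)\|_{L^2(-1,1)}^2=2$, and
\[
 f=\mathbf Tf,\qquad \mathbf Tf(r,t)\doteq-\frac12\int_r^\infty V(r')\int_{|t'-t|<r'-r}f(r',t')\dd t'\dd r'.
\]

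We now show that $f=0$, which is a contradiction. Differentiation gives
\[
 f_t=-\frac12\int_r^\infty V(r')\big(f(r',t+r'-r)-f(r',t-r'+r)\big)\dd r'=\mathbf Tf_t.
\]
By induction, $\partial_t^if=\mathbf T\partial_t^if$ and $|\partial_t^if|\lesssim_ir^{-i-1/4}$. The norm of $\mathbf T$ with respect to $\sup r^i|\cdot|$ is $O(1/i)$. So $\partial_t^if=0$ for large $i$. The last nonzero derivative is a function $y(r)$ with
\begin{equation}\label{yeq}
 y(r)=-\int_r^\infty(r'-r)Vy\dd r',\qquad y''+Vy=0,\qquad |y|+r|y'|\lesssim r^{-1/4}.
\end{equation}
The function $y_1=2r\bar w'-\bar w$ solves the same ODE, and $|y_1|+r|y_1'|\lesssim r^{1/2}$. The Wronskian of $y$ and $y_1$ therefore vanishes, and $y_1$ is a multiple of $y$.

In terms of $\bar\phi=r^{-1/2}\bar w$, this says that $r\bar\phi'=O(r^{-3/4})$. Since $(r\partial_r)^2\bar\phi=\bar\phi/4-\bar\phi^5$, the function $\bar\phi$ tends to $0$ or to $\pm4^{-1/4}$. In the first case $\bar\phi=O(r^{-3/4})$, so $rV$ is integrable and \eqref{yeq} forces $y=0$. In the second case the conserved quantity $\frac12(r\bar\phi')^2-\frac18\bar\phi^2+\frac16\bar\phi^6$ takes its minimum value, so $\bar\phi$ is constant. Then $V=\frac54r^{-2}$ and $y$ is a combination of $r^{1/2}\cos\log r$ and $r^{1/2}\sin\log r$. Again \eqref{yeq} forces $y=0$. This proves \eqref{quarter}.

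\paragraph{Step 3: comparison with one stationary solution} From now on $t=0$. Let
\[
 \phi=r^{-1/2}w,\qquad I(R)=\int_0^R\phi^4\frac{\dd r}r,\qquad v(r)=b+\int_r^1N(r',0)\dd r'.
\]
The integral $I$ is finite by Hardy's inequality. The function $v$ is continuous on $[0,1]$ because $u(0)\in L^{10}$. By \eqref{char},
\begin{equation}\label{error}
 |w_r-v|+|w_t|\lesssim|G_+(r)|+|G_-(-r)|+\Gamma(r).
\end{equation}
By \eqref{quarter}, $\Phi\le|\phi|+Cr^{1/4}$ and $\Gamma(R)\lesssim R^{-1/4}$. Gronwall's inequality in \eqref{volterra} then gives $\Gamma(0)\lesssim e^{CI(R)}\Gamma(R)$ for every $R\le1$.

Choose $Q$ with $Q(0)=v(0)$, and let $\phi_Q=r^{1/2}Q$. Then $\int_0^\infty\phi_Q^4\dd r/r\le3/2$. The difference $v-q'$ vanishes at $r=0$. By \eqref{error} and \eqref{goodtime},
\[
 |(v-q')'|\le\frac{5(\phi^4+\phi_Q^4)}r\,|u-Q|,\qquad |u-Q|(r)\le\sup_{(0,r)}|v-q'|+C\Gamma(0).
\]
A second use of Gronwall's inequality yields
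\begin{equation}\label{compare}
 \Gamma(0)+\sup_{(0,R)}\big(|v-q'|+|u-Q|\big)\lesssim e^{CI(R)}\Gamma(R).
\end{equation}
Suppose that $I(R)=2$ for some $R\le1$. Then $|\phi-\phi_Q|\lesssim r^{1/2}R^{-1/4}$ on $(0,R)$. The triangle inequality in $L^4({\rm d}r/r)$ gives $2^{1/4}\le(3/2)^{1/4}+CR^{1/4}$, so $R\gtrsim1$. As $\phi$ is bounded, we conclude that $I(1)\lesssim1$ in all cases. Now take $R=1$ in \eqref{compare}. Since $\Gamma(1)=\gamma$, the proposition follows from \eqref{error} and \eqref{goodtime}.
\end{proof}

\begin{remark}\label{rem:Shen}
This recovers Shen's result that $J=1$ in Theorem \ref{thm:DKM}. Apply the proposition to the cylinder of radius $(T-t)/10$ centred at time $t$. For a type II solution, $K$ stays bounded by \eqref{trace}. Thus $u-Q=O((T-t)^{-1/2})$ in the cylinder, along a sequence of times tending to $T$. The scale of $Q$ must then be comparable to every $\lambda_j$.
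\end{remark}

\section{Estimates near the light cone}

In this section $u$ is a radial solution on $[-2,0)$, and $\|\vec u(t)\|_{\cH}\le M$ for $t\le-1/10$. We use Lemma \ref{lem:lyap} with $r_0=0$, $R=5$ and $\sigma=2^{-s}$, and regard $\cE,\cN,\cD$ as functions of $s\ge0$. Thus
\begin{equation}\label{lyap}
 c\,\cN-C\le\cE\le\cN,\qquad \cE'\le C_0-c\,\cD,\qquad \cN(s)+\int_0^s\cD\le C(M)+Cs.
\end{equation}
Put $z=\eta/\xi$ and ${\rm d}\nu=\xi^{-1}\dd\xi\dd\eta$, and let
\[
 I_k=[2^{-k-1},2^{-k}],\qquad \Omega_k=\{\xi\in I_k,\ 0\le z\le3/5\}.
\]
The light cone is $z=0$. The set $1/2\le z\le3/5$ is the shell $3\le r/|t|\le4$. By Fubini's theorem,
\begin{equation}\label{fubini}
 \iint_{\xi\in I_k,\,t<0}\beta(r/|t|)H\dd\nu\lesssim D_k\doteq\int_k^{k+5}\cD,\qquad \iint_{\Omega_k}H\dd\nu\lesssim\int_k^{k+5}\cN.
\end{equation}
The incoming radiation is measured by
\[
 G(\eta)=w_\eta[1,\eta],\qquad \omega_k=\int_{|\eta|\le2^{-k-1}}G^2\dd\eta.
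\]
For $|\eta|\le1/2$, $G(\eta)$ differs from the value of $w_\eta$ at $(r,t)=(1+\eta,-1)$ by at most $C(M)$. Hence $\omega_k\le C(M)$ and $\omega_k\to0$. For fixed $M$, this convergence is uniform when $\vec u(-1)$ stays in a compact subset of $\cH$.

Finally, with a small absolute constant $\varepsilon\le1/8$ and a large constant $C(M)$, set
\begin{equation}\label{ddef}
 d_j=1+C(M)2^{-\varepsilon j}+\sum_{k\ge0}2^{-\varepsilon|j-k|}(D_k+\omega_k).
\end{equation}
Then $d_k\le2^{\varepsilon|j-k|}d_j$, and $d_0$ is bounded in terms of $M$.

\begin{lemma}\label{lem:weighted}
For all $j\ge0$,
\[
 \iint_{\Omega_j}z^{-1/3}\left(w_\xi^2+zp+z^2w_\eta^2\right)\dd\nu\lesssim d_j.
\]
\end{lemma}
\begin{proof}
Let $f,g,h$ be compactly supported multipliers, with $h=0$ on $\eta=0$. Integrating \eqref{null} and \eqref{virial} over $\eta>0$ gives
\begin{align}
 \iint\Big(f_\eta w_\xi^2+\big(f_\xi-\tfrac{2f}r\big)p\Big)\dd\xi\dd\eta&=-\int_{\eta=0}fw_\xi^2\dd\xi,\label{mult1}\\
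 \iint\Big(g_\xi w_\eta^2+\big(g_\eta-\tfrac{2g}r\big)p\Big)\dd\xi\dd\eta&=-\int_{\eta=0}gp\dd\xi,\label{mult2}\\
 \iint\Big(h(3p-w_\xi w_\eta)+\tfrac12h_{\xi\eta}w^2\Big)\dd\xi\dd\eta&=0.\nonumber
\end{align}
Fix a smooth function $0\le\chi\le1$ with $\chi(z)=1$ for $z\le1/2$ and $\chi(z)=0$ for $z\ge3/5$. Let $\theta(\xi)=\min\{2^j\xi,(2^j\xi)^{-1}\}^\varepsilon$. We take
\[
 (f,g,h)=\chi(z)\theta(\xi)\Big(z^{2/3},\ -3z^{5/3},\ \frac{7z^{2/3}}{2\xi}\Big),
\]
cut off smoothly across $\xi\in[1,2]$ and across $\xi\in I_l$ with $l$ large. All boundary terms vanish. We add the three identities.

Consider the region $z\le1/2$, away from the two cut-offs. Since $2/r\le4/\xi$ and $g\le0$, the terms that involve neither $\theta'$ nor $w^2$ have a sum at least
\[
 \frac{\theta z^{-1/3}}\xi\Big(\frac23w_\xi^2-\frac72zw_\xi w_\eta+5z^2w_\eta^2+\Big(\frac{21}2-\frac23-4-5\Big)zp\Big).
\]
This is coercive, because $(7/2)^2<40/3$ and the last coefficient is $5/6$. As $|\xi\theta'|\le\varepsilon\theta$, the terms of $f_\xi$ and $g_\xi$ that contain $\theta'$ are absorbed if $\varepsilon$ is small. For any $\varepsilon'>0$ we have
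\[
 |h_{\xi\eta}|w^2\lesssim\frac{\theta z^{-1/3}}{\xi}\,p^{1/3}\xi^{-2/3}\le\frac{\theta z^{-1/3}}\xi\Big(\varepsilon'zp+\frac{C(\varepsilon')}{z^{1/2}\xi}\Big).
\]
The first part is absorbed. The second has a bounded integral, since $z^{-5/6}$ is integrable.

It remains to bound the other regions. By \eqref{fubini}, the shell contributes at most $C\sum_k2^{-\varepsilon|j-k|}(1+D_k)$. The region $\xi\in[1,2]$ contributes at most $C(M)2^{-\varepsilon j}$. By \eqref{lyap} and \eqref{fubini}, the region $\xi\in I_l$ contributes at most $2^{-\varepsilon(l-j)}(C(M)+Cl)$. Let $l\to\infty$.
\end{proof}

The size of $w$ on the light cone is described by
\[
 a_k=\int_{I_k}w_\xi[\xi,0]^2\dd\xi,\qquad p_k=\int_{I_k}p[\xi,0]\dd\xi,\qquad S_k=\sup_{I_k}\frac{w[\xi,0]^4}{\xi^2},
\]
and by the envelope
\[
 A_j=2\max_{0\le k\le j}2^{-(j-k)/4}(1+\omega_k+S_k).
\]
Note that $A_{j-n}\le2^{n/4}A_j$.

\begin{lemma}\label{lem:strip}
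There is an absolute constant $0<c_1\le1/4$ such that, for $\xi\in I_j$ and $\eta_j=c_12^{-j}/A_j$,
\[
 \int_{-\eta_j}^{\eta_j}p[\xi,\eta]\dd\eta\lesssim A_j^{1/2},\qquad \int_{-\eta_j}^{\eta_j}w_\eta[\xi,\eta]^2\dd\eta\lesssim A_j^{3/2}.
\]
\end{lemma}
\begin{proof}
Write $A=A_j$, and dilate so that $I_j$ becomes $[1/2,1]$. With $X=2^j$ and the dilated $G$, we have
\begin{equation}\label{goursat}
 w[\xi,\eta]=w[\xi,0]+\int_0^\eta\Big(G(\eta')+\frac14\int_\xi^XN[\xi',\eta']\dd\xi'\Big)\dd\eta'.
\end{equation}
For $1/2\le\xi\le X$, the definition of $A$ gives $|w[\xi,0]|\le A^{1/4}\xi^{9/16}$. Suppose that $|w|\le2A^{1/4}\xi^{9/16}$ for these $\xi$ and for $|\eta|\le\eta_*$, where $\eta_*\le c_1/A$. There $r\simeq\xi$, so $|N|\lesssim A^{5/4}\xi^{-19/16}$. Hence
\[
 |w_\eta-G|\lesssim A^{5/4},\qquad |w[\xi,\eta]-w[\xi,0]|\le(c_1\omega_j/A)^{1/2}+Cc_1A^{1/4}.
\]
If $c_1$ is small, this improves the assumed bound. By continuity the bound holds with $\eta_*=c_1/A$, and both estimates follow.
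\end{proof}

\begin{lemma}\label{lem:recursion}
Let $P_j=\sum_{k=0}^j2^{-(j-k)/8}(d_k+p_k)$. For $0\le i\le j$,
\begin{gather}
 a_j\lesssim A_j^{2/3}d_j,\qquad \iint_{\Omega_j}w_\eta^2\dd\nu\lesssim A_j^{5/3}d_j,\qquad A_j\lesssim(d_jP_j)^{3/4},\label{rec1}\\
 \sum_{k=i}^jP_k\lesssim d_i^{9/4}P_i^{5/4}+\sum_{k=i}^jd_k^3.\label{rec2}
\end{gather}
\end{lemma}
\begin{proof}
Use Lemma \ref{lem:strip} where $\eta\le\eta_j$. In the rest of $\Omega_j$ we have $z\gtrsim1/A_j$, and we use Lemma \ref{lem:weighted}. This gives the second estimate in \eqref{rec1}, as well as
\[
 \iint_{\Omega_j}p\dd\nu\lesssim A_j^{2/3}d_j.
\]
For $i<j$, let $\theta(\xi)$ equal $1$ on $I_{i+1}\cup\dots\cup I_j$, decrease linearly to $0$ on $I_i$, and vanish elsewhere. Insert $f=g=\chi(z)\theta(\xi)$ in \eqref{mult1} and \eqref{mult2}. The jump of $\theta$ at $\xi=2^{-j-1}$ adds a nonnegative term to each left side, which we may drop. The terms containing $\chi'$ are supported in the shell. From \eqref{mult1} with $i=j-1$ we get $a_j\lesssim A_j^{2/3}d_j$. For $j=0$ the same argument gives $a_0\le C(M)\le d_0$. From \eqref{mult2} we get
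\begin{equation}\label{psum}
 \sum_{k=i+1}^jp_k\lesssim A_i^{5/3}d_i+\sum_{k=i}^jA_k^{2/3}d_k.
\end{equation}

Let $k$ attain the maximum in the definition of $A_j$. Then $A_k=2(1+\omega_k+S_k)=2^{(j-k)/4}A_j$. By \eqref{GN}, $S_k\lesssim(a_kp_k)^{1/2}+p_k^{2/3}$. Therefore
\[
 A_k\lesssim d_k+p_k^{2/3}+A_k^{1/3}(d_kp_k)^{1/2},
\]
and so $A_k^{4/3}\lesssim d_k(d_k+p_k)$. Since $\varepsilon\le1/8$, it follows that
\[
 A_j^{4/3}\lesssim2^{-(j-k)/3}d_k(d_k+p_k)\le d_jP_j.
\]
This completes \eqref{rec1}. Inserting the last estimate in \eqref{psum}, we obtain
\[
 \sum_{k=i}^jP_k\lesssim P_i+\sum_{k=i+1}^j(d_k+p_k)\lesssim d_i^{9/4}P_i^{5/4}+\sum_{k=i}^jd_k^{3/2}P_k^{1/2}.
\]
Young's inequality gives \eqref{rec2}.
\end{proof}

We can now bound the local energy at a good scale.

\begin{proposition}\label{prop:good}
Let $\Lambda\ge1$, and let $j$ be sufficiently large in terms of $M$ and $\Lambda$. If
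\begin{equation}\label{good}
 \sum_{k=j-n}^jd_k\le\Lambda(n+1)\qquad\hbox{for all }0\le n\le j,
\end{equation}
then $\cE(j)\le C(\Lambda)$.
\end{proposition}
\begin{proof}
Constants may depend on $\Lambda$. Let $Y_n$ be the sum of $P_k$ over $\max\{j-n,0\}\le k\le j$. We show by downward induction that $Y_n\le n^4$ for all $n\ge n_0(\Lambda)$.

If $n\ge j/2$, then \eqref{rec2} with $i=0$ gives $Y_n\le C(M)+Cj^3\le n^4$, because $j$ is large. Let $n_0\le n<j/2$ and assume that $Y_{2n}\le16n^4$. By Chebyshev's inequality there is $i\in[j-2n,j-n]$ with $d_i\lesssim1$ and $P_i\lesssim n^3$. Then \eqref{rec2} and \eqref{good} give $Y_n\le Cn^{15/4}+Cn^3\le n^4$, provided $n_0$ is large.

In particular $P_j\lesssim1$, and so $A_j\lesssim1$. By \eqref{rec1}, for each fixed $n$,
\begin{equation}\label{allbounded}
 d_{j-n}+A_{j-n}+a_{j-n}+p_{j-n}+\iint_{\Omega_{j-n}}w_\eta^2\dd\nu\le C(n).
\end{equation}
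Dilate so that $I_j$ becomes $[1/2,1]$. The half-width of the strip in Lemma \ref{lem:strip} at index $j-n$ becomes $c_12^n/A_{j-n}\gtrsim2^{3n/4}$. Fix $n=n(\Lambda)$ so that this is at least $10$, and put $X=2^n\ge40$. Integrate \eqref{sideways} over
\[
 \{r\ge1,\ \xi\le X,\ -10\le\eta\le0\}.
\]
The flux through $\eta=0$ is bounded by \eqref{allbounded}. The flux through $\xi=X$ is bounded by Lemma \ref{lem:strip}. The side $\eta=-10$ has a favourable sign. We obtain
\[
 \int_{-11}^{-1}H(1,t)\dd t\lesssim1.
\]
By Proposition \ref{prop:axis}, $\sE\le C$ at some point of this segment. By \eqref{energy}, the same holds on the whole segment, whose upper end is $[\xi,\eta]=[2,0]$. By \eqref{energy} and \eqref{allbounded},
\[
 \sE[\xi,\eta]\le C+\int_0^\eta w_\eta[\xi,\eta']^2\dd\eta',\qquad 2\le\xi\le X,\quad 0\le\eta<\xi.
\]
In the dilated variables $\cE(j)=2\iint_{r>0}\psi\sE\dd r\dd t$, and $3\le\xi\le12$ on the support of the integrand. After Fubini's theorem, $w_\eta^2$ carries the weight $\int_\eta^\infty\psi\dd\eta'$. This weight is bounded. Where $r/|t|\ge4$ it is also $O(\beta(r/|t|))$, since $\beta$ decreases there. Hence \eqref{allbounded} and \eqref{fubini} give $\cE(j)\le C$.
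\end{proof}

\section{Solutions leaving the ground states}

Let $\mathcal L=-\Delta-5W^4$ and $\mathbf\Lambda=\frac12+r\partial_r$. We recall some standard facts (see \cite{DM,KNS}). The operator $\mathcal L$ has exactly one negative eigenvalue $-e_0^2$. It is simple, with a positive radial Schwartz eigenfunction $Y$, and $(Y,\mathbf\Lambda W)=0$ for the $L^2$ pairing. Fix a radial $Z\in C_c^\infty$ with $(Z,\mathbf\Lambda W)\ne0$. For radial $f\in\dot H^1$ with $(f,Z)=0$, we have $(\mathcal Lf,f)\ge c\|\nabla f\|_2^2-C(f,Y)^2$.

The proof of the next lemma uses the expansion of $W^+$ from \cite{DM}. It also uses the positivity of the 3D wave kernel, in the manner of Caffarelli-Friedman \cite{CF}.

\begin{lemma}\label{lem:Wplus}
Let $T_1$ be the blow-up time of $W^+$. As $\sigma\to0$,
\[
 \sigma^{1/2}W^+(\sigma x,T_1+\sigma t)\to\kappa|t|^{-1/2}\qquad\hbox{in }C^1_{loc}(\R^3\times(-\infty,0)).
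\]
\end{lemma}
\begin{proof}
We seek a solution $u=W+D$ with $D=\sum_{k\ge1}e^{ke_0t}Y_k$ and $Y_1=Y$. This requires $(\mathcal L+k^2e_0^2)Y_k=F_k$, where $F_k$ is the coefficient of $e^{ke_0t}$ in $(W+D)^5-W^5-5W^4D$. It is a polynomial in $W,Y_1,\dots,Y_{k-1}$ with nonnegative coefficients.

For $k\ge2$ the resolvents $(\mathcal L+k^2e_0^2)^{-1}$ preserve positivity and are uniformly bounded on the algebra $H^6$. So $Y_k\ge0$, and $\|Y_k\|_{H^6}$ is at most the $k$-th Taylor coefficient of the analytic function $y(\zeta)$ defined near $0$ by $y=C\zeta+C(y^2+\dots+y^5)$. Hence the series converges for $t\le t_1$, if $t_1$ is sufficiently negative. Since $\int\nabla W\cdot\nabla D=\int W^5D>0$, Theorem \ref{thm:DM} shows that $u$ is a time translate of $W^+$. We identify the two. By persistence of regularity, $D$ stays in $H^6$ until $T_1$.

Each $Y_k$ is radially nonincreasing. Indeed, by induction,
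\[
 (\mathcal L+k^2e_0^2)\partial_1Y_k=\partial_1F_k+5\partial_1(W^4)Y_k\le0\qquad\hbox{in }\{x_1>0\}.
\]
So $f=(\partial_1Y_k)_+\mathbf 1_{x_1>0}\in H^1$ satisfies $((\mathcal L+e_0^2)f,f)\le0$. It is then a multiple of $Y$ that vanishes on a half-space, so $f=0$.

We use the following comparison principle, which is proved by iterating Duhamel's formula. Suppose that $\square f\ge Vf$ for $t\ge t_1$ in a backward light cone, where $\square=\partial_t^2-\Delta$ and $V\ge0$ is locally bounded. If the free wave with data $\vec f(t_1)$ is nonnegative in the cone, then so is $f$. When $\vec f$ decays exponentially in $H^2\times H^1$ as $t\to-\infty$, this free wave is the retarded potential of $\mathbf 1_{t<t_1}\square f$.

The partial sums $D_K$ satisfy $\square D_K\le(W+D_K)^5-W^5$. Comparison gives $D_K\le D$ for all $t<T_1$. By monotone convergence, $\lim D_K$ solves the same integral equation as $D$, and hence equals $D$. Thus the series is valid up to $T_1$. In particular $u$, $u_t$ and $u_{tt}$ are positive and radially nonincreasing. Moreover $h(t)=u(0,t)\to\infty$ as $t\to T_1$. Otherwise $D$ would solve a linear wave equation with a bounded potential, and $u$ would have finite $L^5L^{10}$ norm near $T_1$.

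Next let $f=\Delta u+Bu_t$, where $B$ is a constant. Then
\[
 \square f=5u^4f+20u^3|\nabla u|^2\ge5u^4f.
\]
The free wave with the data of $u_t$ at time $t_1$ is continuous and strictly positive for $t\ge t_1$. So for large $B$, the free wave with data $\vec f(t_1)$ is positive on $\{|x|\le1+T_1-t,\ t_1\le t\le T_1\}$. We conclude that
\begin{equation}\label{semiconvex}
 \Delta u\ge-Bu_t\ge-Bh'\qquad\hbox{for }|x|\le1,\ t_1\le t<T_1.
\end{equation}
Since $\Delta u(0,t)\le0$, we have $h^5-Bh'\le h''\le h^5$. The upper bound gives $h'^2\le h^6/3+C$. The lower bound then gives $h'^2\ge h^6/3-Ch^4$. Therefore $h\sim\kappa(T_1-t)^{-1/2}$ and $h'\lesssim(T_1-t)^{-3/2}$. Integrating \eqref{semiconvex} over balls, we get $0\le-u_r\lesssim r(T_1-t)^{-3/2}$. Hence the dilated functions and their spatial gradients converge as claimed. Their time derivatives converge as well, by convexity in $t$.
\end{proof}

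The next lemma is a standard modulation argument. We include it because the classification theorem of \cite{DM} assumes $u(0)\in L^2$ when $\|\nabla u\|_2>\|\nabla W\|_2$.

\begin{lemma}\label{lem:unstable}
The following holds if $\delta_0>0$ is small. Let $v$ be a radial solution with $E(v)\le E(W)$, and suppose that $\dist(\vec v(t),\cW)\le\delta_0$ for all $t\le0$ in its lifespan. Then $v$ is $W$ or $W^\pm$, up to a sign, a dilation and a time translation.
\end{lemma}
\begin{proof}
Reverse time and fix the sign. Write $\vec v(t)$ as the dilation to scale $\lambda(t)$ of $(W+f_0,f_1)$, with $(f_0,Z)=0$ and $\|f\|_{\cH}\lesssim\delta_0$. Let ${\rm d}\tau={\rm d}t/\lambda$. By the local theory near $W$, the variable $\tau$ ranges over $[0,\infty)$. The equations are
\begin{align*}
 \partial_\tau f_0&=f_1+\frac{\lambda_\tau}\lambda\mathbf\Lambda(W+f_0),\\
 \partial_\tau f_1&=-\mathcal Lf_0+\frac{\lambda_\tau}\lambda(\mathbf\Lambda+1)f_1+O(W^3f_0^2+|f_0|^5).
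\end{align*}
Set $a_\pm=(e_0f_0\pm f_1,Y)$. Pairing with $Z$ and $Y$ gives
\[
 |\lambda_\tau/\lambda|\lesssim\|f\|_{\cH},\qquad \partial_\tau a_\pm=\pm e_0a_\pm+O(\|f\|_{\cH}^2).
\]
The coercivity of $\mathcal L$ and $E(v)\le E(W)$ give $\|f\|_{\cH}\lesssim|a_+|+|a_-|$. If $|a_+|>|a_-|$ at some time, then this inequality persists and $|a_+|$ grows exponentially, which is impossible. So $|a_+|\le|a_-|$ always, and $\|f\|_{\cH}\lesssim e^{-e_0\tau/2}$. Hence $\lambda$ has a positive limit, and $\vec v$ converges to a ground state exponentially in $t$. Now apply Theorem \ref{thm:DM}.
\end{proof}

\begin{proposition}\label{prop:nearW}
There is $\delta_2>0$ with the following property. If $v$ is a radial solution on $[t_1,T)$, $T<\infty$, and $\dist(\vec v(t_1),\cW\cup\{0\})<\delta_2$, then $v$ satisfies (a), (b) or (c).
\end{proposition}
\begin{proof}
A solution that is bounded in $\cH$ satisfies (a) or (b), by Theorem \ref{thm:DKM} and Remark \ref{rem:Shen}. This includes small solutions. So if the proposition fails, there are unbounded counterexamples $v_n$ whose initial distance to $\cW$ tends to zero. Translate the first time at which this distance equals $\delta_0$ to $t=0$. After a change of sign and a dilation, $v_n$ is defined on $[-\tau_n,T_n)$ and $\|\vec v_n(0)-(W,0)\|_{\cH}\le2\delta_0$.

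Along a subsequence, $\tau_n\to\tau\in[0,\infty]$ and $\vec v_n(0)$ converges weakly. Let $v$ be the solution with the limiting data. The difference $\vec v_n(0)-\vec v(0)$ is small and weakly null. By the Brezis-Lieb lemma,
\begin{equation}\label{BL}
 E(W)=\lim E(v_n)\ge E(v)+c\limsup\|\vec v_n(0)-\vec v(0)\|_{\cH}^2.
\end{equation}
For the same reason, perturbation theory (see \cite{BG}) gives $\vec v_n(t_n)\rightharpoonup\vec v(t)$ whenever $t_n\to t$ in the lifespan of $v$.

The weak closure of $\cW$ is $\cW\cup\{0\}$. If $-\tau$ is in the lifespan of $v$, then $v$ is stationary, and therefore a ground state. Otherwise $\vec v(t)$ is within $\delta_0$ of $\cW\cup\{0\}$ for all $t\le0$ in its lifespan, and by continuity it is within $\delta_0$ of $\cW$. In both cases Lemma \ref{lem:unstable} applies. Thus $E(v)=E(W)$, and the data converge strongly by \eqref{BL}. So $\dist(\vec v(0),\cW)=\delta_0$, and $v$ is $W^-$ or $W^+$ up to symmetries.

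If $v$ is $W^-$, then $v_n$ scatters for large $n$, and so it is bounded. If $v$ is $W^+$, Lemma \ref{lem:Wplus} provides a time $t_2>0$ at which $v$ satisfies the hypothesis of Corollary \ref{cor:Don} with $\delta_1/2$ in place of $\delta_1$. For large $n$, $v_n$ is close to $v$ on $[0,t_2]$, and $T_n>t_2$ because $v_n$ is unbounded. Then $v_n$ satisfies (a) or (c). Both cases are contradictory.
\end{proof}

\section{Proof of main theorems}

\subsection{The blow-up rate}

\paragraph{Energy in the cone} We first work in the setting of Section 4, and show that $\cE(S)\le C$ for all large $S$. The threshold for $S$ will depend only on $M$ and on the rate at which $\omega_k\to0$.

Let $s_1$ maximize $\cE(s)+s$ on $[0,S]$, and put $E_1=\cE(s_1)\ge\cE(S)$. We may assume $E_1\ge2$. By \eqref{lyap},
\[
 S-C\le E_1+s_1\le C(M)+(C_0+1)s_1.
\]
So $s_1$ is large, and $\ell=\lceil\varepsilon^{-1}\log_2E_1\rceil$ is much smaller than $s_1$. By \eqref{lyap} and the choice of $s_1$,
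\[
 \int_s^{s_1}\cD\lesssim s_1-s\quad(0\le s\le s_1),\qquad \int_{s_1}^s\cD\lesssim E_1+s-s_1\quad(s\ge s_1).
\]
Let $j_1=\lfloor s_1\rfloor-\ell$. We claim that, for an absolute constant $\Lambda$,
\begin{equation}\label{dsum}
 \sum_{k=j_1-n}^{j_1}d_k\le\Lambda(n+\ell),\qquad 0\le n\le j_1.
\end{equation}
Indeed, the terms $D_k$ in \eqref{ddef} contribute at most
\[
 C\int_0^\infty2^{-\varepsilon\dist(s,[j_1-n,j_1])}\cD(s)\dd s\lesssim n+\ell+2^{-\varepsilon\ell}E_1\lesssim n+\ell.
\]
The remaining terms of $d_k$ form a bounded sequence that tends to $1$. They contribute at most $2(n+1)$ once $j_1$ is large. This proves \eqref{dsum}.

Choose $j\in\{-1,\dots,j_1\}$ that maximizes $\sum_{k=j+1}^{j_1}(d_k-2\Lambda)$. The maximum is nonnegative, so \eqref{dsum} gives $j\ge j_1-\ell$. By maximality, \eqref{good} holds with the constant $2\Lambda$. Proposition \ref{prop:good} and \eqref{lyap} now give
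\[
 E_1\le\cE(j)+C_0(2\ell+1)\le C+C\log E_1.
\]
Hence $E_1\le C$. It follows that $\cE(S)\le C$ and $\cN(S)\le C$.

Now let $u$ be as in Theorem \ref{thm:rate}. After a dilation and a translation, $u$ is defined on $[-3,0)$ and $T=0$. The argument above applies to every translate $u(\cdot,t_0+\cdot)$ with $t_0\in[-1,0]$. The threshold is uniform in $t_0$, because $\vec u([-3,-1/10])$ is compact in $\cH$. So there is $\sigma_0=\sigma_0(u)>0$ such that
\begin{equation}\label{cone}
 \int_{t_0-2\sigma}^{t_0-\sigma}\int_0^{4(t_0-t)}H\dd r\dd t\lesssim\sigma,\qquad -1\le t_0\le0,\quad 0<\sigma\le\sigma_0.
\end{equation}

\paragraph{Other centres} We use Lemma \ref{lem:lyap} with $R=3$ and any $r_0\ge0$, and regard $\cE$ and $\cN$ as functions of $\sigma$. If $r_0\le\sigma\le\sigma_0$, then $\cN(\sigma)\lesssim1$ by \eqref{cone} with $t_0=0$. If $\sigma<\sigma_1=\min\{r_0,\sigma_0\}$, integration of the differential inequality gives
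\[
 \cE(\sigma)\le\cE(\sigma_1)+Cr_0^2/\sigma^2.
\]
When $r_0\le\sigma_0$, we have $\cE(\sigma_1)\le C$. When $r_0>\sigma_0$, we have $\cE(\sigma_1)\le C(u)$, and this is at most $r_0^2/\sigma^2$ if $\sigma$ is small in terms of $u$. Hence for all small $\sigma$ and all $r_0\ge0$,
\begin{equation}\label{offcentre}
 \frac1\sigma\int_{-2\sigma}^{-\sigma}\int_{|r-r_0|<2\sigma}H\dd r\dd t\lesssim\Big(1+\frac{r_0}\sigma\Big)^2.
\end{equation}

\paragraph{Conclusion} Denote the right side of \eqref{trace} by $B$. By \eqref{GN},
\[
 w(r,t)^4\lesssim r^2B+(r^4B/\delta)^{2/3}.
\]
Let $|t|$ be small. If $r\le|t|$, take $\delta=r/2$. Then $B\lesssim1$ by \eqref{cone} with $t_0=t+r$, and so $|u|\lesssim r^{-1/2}$. If $r\ge|t|$, take $\delta=|t|/2$. Then $B\lesssim r^2/t^2$ by \eqref{offcentre}, and so $|u|\lesssim|t|^{-1/2}$. This proves \eqref{pointwise}.

For \eqref{localnorm}, let $\sigma=|t|/2$ and $r_0=|x|$. We have $r^2(|\nabla_{t,x}u|^2+u^6)\lesssim H+u^2$. The ball $\{|x'-x|<2\sigma\}$ meets each sphere centred at the origin in a solid angle $O((1+r_0/\sigma)^{-2})$. So the term $H$ is controlled by \eqref{offcentre}. The term $u^2$ is controlled by \eqref{pointwise} if $r_0\ge4\sigma$. Otherwise it is controlled by \eqref{offcentre} and Hardy's inequality $\int_0^{6\sigma}u^2\dd r\le4\int_0^{6\sigma}w_r^2\dd r$. Theorem \ref{thm:rate} is proved. \qed

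\subsection{The singularity at the origin}

We now prove Theorem \ref{thm:class}, again with $T=0$.

\paragraph{Limits on the light cone} On $\eta=0$, \eqref{energy} reads
\[
 -\frac{{\rm d}\sE}{{\rm d}s}=\frac12\Big(\big(U'-\tfrac12U\big)^2-\tfrac13U^6\Big).
\]
For large $s$, $U$ is bounded. By \eqref{cone}, each unit interval of large $s$ contains a point at which $|\sE|\le C$. Therefore
\begin{equation}\label{flux}
 \int_{s_1}^{s_2}\Big(U'^2+\frac13U^2(\kappa^4-U^4)\Big)\dd s\le C\qquad\hbox{for all large }s_1<s_2.
\end{equation}
In particular $U$ is bounded in $H^1$ on unit intervals, and so it is uniformly continuous.

Let $\mathcal O$ be the set of locally uniform limits of $U(s_n+\cdot)$ with $s_n\to\infty$. It is closed and translation invariant, and its elements satisfy \eqref{flux}. If an element satisfies $|U_\infty|\le\kappa$, then $U_\infty'\in L^2(\R)$, so some of its translates converge to a constant. If (d) fails, there are intervals of length tending to infinity on which either the oscillation of $U$ tends to zero or $|U|\le\kappa+o(1)$. In both cases $\mathcal O$ contains a constant $b$. We assume this, and show that (a), (b) or (c) holds.

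\paragraph{The limit away from the axis} Suppose that $U(s_n+\cdot)\to b$. Let $\sigma_n=e^{-s_n}$, $u_n=\sigma_n^{1/2}u(\sigma_n\cdot,\sigma_n\cdot)$ and $w_n=ru_n$. Fix a small $\xi_1>0$. Then $w_n$ satisfies \eqref{goursat} with $X=\xi_1/\sigma_n$, and with a function $G_n$ that tends to zero in $L^2_{loc}$.

On each set $\{\xi_0\le\xi\le X,\ |\eta|\le\eta_0\}$ with $\eta_0<\xi_0$, \eqref{pointwise} gives $|w_n|\le C\xi^{1/2}$ and $|N_n|\le C\xi^{-3/2}$, with $C=C(\xi_0,\eta_0)$. So the $w_n$ are locally equicontinuous in $\{|\eta|<\xi\}=\{r>0,\ t<0\}$. Every limit $\bar w$ obeys the same bounds and solves
\[
 \bar w[\xi,\eta]=b\sqrt{\xi/2}+\frac14\int_0^\eta\!\!\int_\xi^\infty\frac{\bar w^5}{r^4}\dd\xi'\dd\eta'.
\]
Such a solution is unique, by Gronwall's inequality in $\eta$ for the norm $\sup_{\xi\ge\xi_0}\xi^{-1/2}|\cdot|$. It is therefore invariant under dilations.

Write $\bar w=r^{1/2}\phi(\tau)$ for $t=-r\cos\tau$ and $0\le\tau<\pi/2$. Since $\bar w$ is $C^1$ in $\eta$ and $\eta/\xi=\tan^2(\tau/2)$, we find
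\[
 \phi''+\phi/4=\phi^5,\qquad \phi(0)=b,\qquad \phi'(0)=0.
\]
For $|b|\ge\kappa$, this solution blows up at
\[
 \tau=\int_1^\infty\Big(\frac{b^4(y^6-1)}3-\frac{y^2-1}4\Big)^{-1/2}\dd y.
\]
This time is strictly decreasing in $|b|$. It equals $\pi/2$ for $b=\kappa$, where $\phi=\kappa(\cos\tau)^{-1/2}$. Hence $|b|\le\kappa$, and \eqref{flux} forces $b\in\{0,\pm\kappa\}$. By uniqueness, $\bar w=br|t|^{-1/2}$.

By \eqref{flux}, $\limsup_n\int_{|s-s_n|<L}U'^2\le C$ for every $L$. By the pigeonhole principle and a diagonal argument, we may change the $s_n$ so that in addition $U'(s_n+\cdot)\to0$ in $L^2_{loc}$. Now differentiate \eqref{goursat}. We see that $\nabla_{t,r}(w_n-\bar w)\to0$ in $L^2$ on horizontal and vertical segments, uniformly for segments in a compact subset of $\{r>0,\ t<0\}$.

\paragraph{The limit near the axis} For small $\rho>0$, dilate the cylinder $\{r\le\rho,\ |t+1|\le5\rho\}$ to unit radius. Then $\bar w$ becomes $b\rho^{1/2}r(1-\rho t)^{-1/2}$. So for large $n$, Proposition \ref{prop:axis} applies to $u_n$ with $K=1$, with $b\rho^{1/2}$ in place of $b$, and with $\gamma\lesssim\rho^{3/2}$. Let $\rho=\rho_n\to0$ sufficiently slowly. We obtain times $t_n\to-1$ and stationary solutions $Q_n$ such that, at $t=t_n$,
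\begin{gather*}
 \int_0^{\rho_n}|\nabla_{t,r}(w_n-rQ_n)|^2\dd r+\sup_{r\le\rho_n}|u_n-Q_n|\to0,\\
 \int_{\rho_n/2}^5|\nabla_{t,r}(w_n-\bar w)|^2\dd r+\sup_{\rho_n/2\le r\le5}|u_n-b|\to0.
\end{gather*}
In particular $Q_n(\rho_n)\to b$ and $Q_n(\rho_n/2)\to b$.

Suppose that $b=\pm\kappa$. Since $Q_n^{-2}=\lambda_n/3+r^2/\lambda_n$ is affine in $r^2$, we get $Q_n(0)\to b$. So $Q_n$ does not concentrate, and $\vec u_n(t_n)\to(b,b/2)$ in $H^1\times L^2(|x|<2)$. Corollary \ref{cor:Don} gives (a) or (c).

Suppose that $b=0$. For large $n$, either $Q_n=0$, or $\lambda_n\ge1$, or $\lambda_n\le\rho_n^2$. In the first two cases $\int_0^{\rho_n}|(rQ_n)'|^2\dd r\to0$. In the third case $\int_{\rho_n}^\infty|(rQ_n)'|^2\dd r\to0$. At time $t_n$, extend $w_n$ by a constant and $\partial_tw_n$ by zero for $r>5$. Let $v_n$ be the solution with these data. Then
\[
 \dist(\vec v_n(t_n),\cW\cup\{0\})\to0.
\]
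By finite speed of propagation, $v_n=u_n$ for $r<5-(t-t_n)$, and $v_n$ equals a small solution for $r>1+(t-t_n)$. Hence $v_n$ exists on $[t_n,0)$ and agrees with $u_n$ for $r<3$. Proposition \ref{prop:nearW} gives (a), (b) or (c).

\paragraph{The remaining assertions} In cases (a) and (b) we have $U\to0$. This follows from $r^{1/2}|f(r)|\lesssim\|f\|_{\dot H^1}$, from $r^{1/2}f(r)\to0$ as $r\to0$ for a fixed radial $f\in\dot H^1$, and from $\lambda(t)\ll|t|$. In case (c), $U-\zeta\kappa$ is square integrable and uniformly continuous near infinity, so $U\to\zeta\kappa$. In case (d), $U$ has no limit. Finally, energy concentrates at the origin in (b) but not in (a). So the four cases are mutually exclusive.

In cases (c) and (d) there is $L$ such that every interval $[e^{-L}\xi',\xi']$ with $\xi'$ small contains a point $\xi$ with $|w[\xi,0]|\ge\frac12\xi^{1/2}$. By \eqref{goursat} and \eqref{pointwise},
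\[
 |w[\xi,\delta\xi]-w[\xi,0]|\lesssim(\delta\xi)^{1/2},\qquad 0<\delta\le1/2.
\]
Hence $|w[\xi,\delta\xi]|\ge\frac14\xi^{1/2}$ for a small absolute $\delta$. If $|t|\le\delta\xi$, the point $[\xi,\delta\xi]$ lies in the backward domain of determinacy of the annulus $\{\delta\xi<|x|<\xi\}$ at time $t$. By the small data theory, the integral of $|\nabla_{t,x}u|^2+u^6$ over this annulus is bounded below by a positive constant. For $t$ close to $0$, the ball $\{|x|<r_0\}$ contains at least $c(L)\log(1/|t|)$ disjoint annuli of this kind. This gives \eqref{loglower} and completes the proof. \qed

\end{document}
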